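# SINGULARITIES AND LINEAR BOUNDS FOR CASTELNUOVO-MUMFORD REGULARITY

Claude

*Autonomous unpublished manuscript*

*Abstract.* We show that the regularity of a homogeneous ideal is at most linear in the degrees of its generators whenever the projective scheme it defines has rational, Du Bois, F-rational or F-pure singularities. No complete intersection hypothesis is made. The coefficient is exponential in the number of variables, and examples show that this cannot be avoided. For an arbitrary ideal we prove a linear bound whose coefficient depends only on the number of variables and on the regularity of the tangent cones of the scheme. The proofs combine Frobenius pullbacks with a uniform Artin-Rees property of Koszul homology.

**Introduction.** Let $k$ be an algebraically closed field and $S=k[x_0,\ldots,x_n]$ with $n\ge1$. Let $I\subset S$ be a nonzero proper ideal generated by forms of degree at most $d$, and set $X=\operatorname{Proj}(S/I)$. We write $\operatorname{reg}(X)$ for the regularity of $S/I^{\rm sat}$. The regularity of $S/I$ can be doubly exponential in $n$, and a basic problem, going back to Bayer and Mumford ([BM]), is to find out which properties of $X$ keep it small.

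For $X$ smooth of codimension $r$ in characteristic zero, Bertram, Ein and Lazarsfeld proved that $\operatorname{reg}(X)\le r(d-1)$ ([BEL]). Chardin and Ulrich extended this to local complete intersections with rational singularities. They also bounded $\operatorname{reg}(S/I)$ linearly in $d$ for such schemes and for their F-rational analogues ([CU]). Further linear bounds are due to Chardin, Fall, de Fernex and Ein, Niu, and Ein, Hà and Lazarsfeld ([Ch], [Fa], [dFE], [Ni], [EHL]).

Away from a set of dimension at most one, all these results require that $X$ be a local complete intersection or that the pair $(\mathbf P^n,rX)$ be log canonical. A rational singularity as simple as the cone over the rational normal quartic satisfies neither condition. The bounds of Dao, De Stefani and Ma ([DDM]) allow other singularities, but impose a condition on the ring $S/I$ at its homogeneous maximal ideal.

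Our first result (Theorem 4.1(a),(b)) removes the complete intersection hypothesis.

**Theorem 0.1.** *If $X$ has rational singularities in characteristic zero, or F-rational singularities in positive characteristic, then*
$$\operatorname{reg}(S/I)\le 5(n+1)^2\,4^n\,d.$$
*If $X$ has Du Bois singularities in characteristic zero, or F-pure singularities in positive characteristic, then*
$$\operatorname{reg}(S/I)\le 3(n+1)^2\,19^{n+1}\,d.$$

Du Bois singularities include the rational and the log canonical ones ([Ko, Ch. 6]), and need not be Cohen-Macaulay. The exponential coefficients are not an artifact of the proof. We construct Du Bois subschemes of $\mathbf P^{9e+2}$ with $\operatorname{reg}(X)>2^{e-1}d$, so a bound of the shape found in [BEL] is false for this class (Example 4.3). For $\operatorname{reg}(S/I)$, exponential growth occurs already with rational singularities (Example 4.4). Thus in both parts of Theorem 0.1 the best coefficient of $d$ is $2^{\Theta(n)}$.

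Our second result (Theorem 4.1(d)) applies to every ideal.

**Theorem 0.2.** *For all $n$ and $\rho$ there is a constant $C(n,\rho)$, independent of $k$, with the following property. If the tangent cones of $X$ at its closed points have regularity at most $\rho$, then*
$$\operatorname{reg}(S/I)\le C(n,\rho)\,d.$$

In a fixed projective space, then, regularity can grow faster than linearly in $d$ only if the singularities become unboundedly complicated. This is what happens for the ideal $(x_0^d,x_1^d,x_0x_2^{d-1}-x_1x_3^{d-1})$ of [Ca], which defines a $d$-fold line and has regularity quadratic in $d$. Our proof gives no explicit value of $C(n,\rho)$. For locally Cohen-Macaulay schemes we obtain an explicit coefficient in terms of multiplicities, and hence a bound $d^{O(n^2)}$ for all such schemes, reduced or not (Theorem 4.1(c)).

We use neither liaison nor Kodaira vanishing. By means of Frobenius we reduce the problem to the study of the sheaves $\mathcal Tor_j(\mathcal O_X,\mathcal O_Y)$, for smooth varieties $Y$ mapping to $X$. The hypothesis on the singularities lets us compute these sheaves from a bounded number of Taylor coefficients of the equations of $X$. Cramer's rule then gives estimates that are linear in $d$.

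**1. From generic splittings to vanishing.** The goal of this section is the vanishing criterion of Theorem 1.3. Its proof is an induction on subvarieties modeled on the proof of Fujita's vanishing theorem ([Fu]). For related uses of Frobenius pullbacks see [Ar] and [DDM], and for the passage from annihilators to vanishing see [Ch].

Varieties are integral. Let $g:Y\to\mathbf P^n$ be a morphism from a projective variety. We write $\mathcal H(j):=\mathcal H\otimes g^*\mathcal O(j)$, and we call a form $h\in S$ *nonzero on $Y$* if $g^*h\ne0$.

*Definition.* A coherent sheaf $\mathcal H$ on $Y$ is *$\delta$-split* if there is a form $h$ of degree $c\le\delta$, nonzero on $Y$, such that $h:\mathcal H(-c)\to\mathcal H$ factors through a finite direct sum of sheaves $\mathcal O_Y(-a)$ with $a\le\delta$.

**Lemma 1.1.** *Let $\varphi:\mathcal H\to\mathcal H'$ be a map whose kernel and cokernel are annihilated by a form $h_0$ of degree $c_0$, nonzero on $Y$. If $\mathcal H'$ is $\delta$-split, then $\mathcal H$ is $(\delta+2c_0)$-split.*

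*Proof.* Define $\psi:\mathcal H'(-2c_0)\to\mathcal H$ by $\psi(x')=h_0x$, where $\varphi(x)=h_0x'$. Then $\psi\varphi=h_0^2$. If $h$ is a form for $\mathcal H'$ as in the definition, then $h_0^2h=\psi\circ h\circ\varphi$ factors as required. $\square$

Let $\beta$ be a map between direct sums of twists of $\mathcal O_Y$, given by a matrix of forms. Choose a minor $h_\beta$ of largest size that is nonzero on $Y$, with $h_\beta=1$ if $\beta=0$. Let $\beta^+$ be the adjugate of the corresponding submatrix, extended by zeros. Cramer's rule gives
$$\beta\beta^+\beta=h_\beta\,\beta .$$
Hence $h_\beta-\beta^+\beta$ takes values in $\ker\beta$, and $h_\beta-\beta\beta^+$ vanishes on $\operatorname{im}\beta$. In particular $h_\beta$ annihilates the torsion of $\operatorname{coker}\beta$.

**Lemma 1.2.** *Let $\alpha:E\to F$, $\beta:E\to E'$ and $\gamma:F'\to F$ be maps of this kind, and set*
$$\Phi=\begin{pmatrix}\beta&0\\ \alpha&\gamma\end{pmatrix}:E\oplus F'\longrightarrow E'\oplus F.$$
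*Assume that the nonzero minors of $\Phi$ have degree at most $c$, and that $F$ is a sum of sheaves $\mathcal O_Y(-a)$ with $a\le c$. Then the image $\mathcal H$ of the map $\ker\beta\to\operatorname{coker}\gamma$ induced by $\alpha$ is $3c$-split.*

*Proof.* We omit twists. Let $u:\mathcal H\to F$ be induced by $h_\gamma-\gamma\gamma^+$. For a local section $y$ of $F$ write $\Phi^+(0,y)=(x,x')$, and let $v(y)\in\mathcal H$ be the class of $\alpha(h_\beta-\beta^+\beta)x$.

Suppose that $y=u(\xi)$, where $\xi$ is the class of $\alpha x_0$ and $\beta x_0=0$. Then $(0,y)=\Phi(h_\gamma x_0,-\gamma^+\alpha x_0)$, and therefore $\Phi(x,x')=h_\Phi\cdot(0,y)$. So $\beta x=0$, and $\alpha x$ has class $h_\Phi h_\gamma\xi$. This shows that $vu=h_\beta h_\Phi h_\gamma$. All three factors are minors of $\Phi$, and $v$ has degree at most $2c$. $\square$

**Theorem 1.3.** *Let $\mathcal F$ be a coherent sheaf on $\mathbf P^n$ and let $w,\delta$ be positive integers. Assume that every closed subvariety $V\subset\mathbf P^n$ of positive dimension is the image of a generically finite morphism $g:Y\to\mathbf P^n$, with $Y$ a smooth projective variety, such that the sheaves $L_jg^*\mathcal F$, $0\le j<n$, have filtrations with $\delta$-split factors, at most $w$ factors in all. Then*
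$$H^i(\mathbf P^n,\mathcal F(\nu))=0\quad\text{for }i>0\text{ and }\nu>nw\delta.$$

*Proof.* Given $V$, let $\mathcal H_1,\ldots,\mathcal H_w$ be the factors, adding zero sheaves if necessary. Let $h_1,\ldots,h_w$ be corresponding forms and put $h:=h_1\cdots h_w$. There is a form $\theta$, nonzero on $V$, such that

(i) $\theta:\mathcal O_V\to\mathcal O_V(\deg\theta)$ factors in the derived category through $\mathcal O_V\to\mathbf Rg_*\mathcal O_Y$,

(ii) $\theta$ annihilates $R^ig_*\mathcal O_Y$ for $i>0$.

Indeed, over a suitable affine open set $V\cap\{\theta_0\ne0\}$ the morphism $g$ is finite and $\mathcal O_V\to g_*\mathcal O_Y$ splits. If $Q$ is the cone of $\mathcal O_V\to\mathbf Rg_*\mathcal O_Y$, the morphism $Q[-1]\to\mathcal O_V$ vanishes on this open set, so it is annihilated by a power of $\theta_0$. A large power of $\theta_0$ thus has both properties.

The quotients of $\mathcal O_V$ by $\theta$ and by $h$ have finite filtrations whose factors are twists of structure sheaves of smaller subvarieties. Starting with $V=\mathbf P^n$ and repeating the construction for these subvarieties, we obtain a finite family $\mathcal V$. The rest of the proof uses only the finitely many data attached to the members of $\mathcal V$.

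If $k$ has characteristic zero, we spread these data out over a finitely generated subring of $k$. After inverting an element, the varieties stay geometrically integral in the fibers, the $Y$ stay smooth, and the forms stay nonzero on them. By generic flatness we may also assume that all the sheaves involved are flat over the base and that their formation commutes with base change. By semicontinuity it suffices to treat one geometric fiber. So we may assume that $k$ has characteristic $p>0$.

For $q=p^e$ let $\mathrm{Fr}_q$ be the $e$-th iterate of the absolute Frobenius, and set $\mathcal F_q:=\mathrm{Fr}_q^*\mathcal F$. We write $H^i_*$ for the graded $S$-module formed by the hypercohomology of all twists, and $O(1)$ for constants independent of $q$. We claim that for $V\in\mathcal V$ and $i>0$,
$$H^i_*(\mathcal F_q\otimes^{\mathbf L}\mathcal O_V)\ \text{ vanishes in degrees }\ge(\dim V)\,w\delta q+O(1).\tag{1}$$
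This is clear if $V$ is a point, since the complex has no cohomology sheaves in positive degrees. We proceed by induction on $\dim V$.

By (ii) and Serre vanishing, $\theta H^i_*(\mathcal O_Y)$ is zero in large degrees for $i>0$. Multiplication by $h_l^q$ on $\mathrm{Fr}_q^*\mathcal H_l$ factors through a sum of sheaves $\mathcal O_Y(-aq)$ with $a\le\delta$. Hence, for $i>0$, the module $\theta h_l^q\,H^i_*(\mathrm{Fr}_q^*\mathcal H_l)$ vanishes in degrees $\ge\delta q+O(1)$.

Frobenius is flat on $\mathbf P^n$ and on $Y$, so $L_jg^*\mathcal F_q=\mathrm{Fr}_q^*L_jg^*\mathcal F$. For $i>0$ only the indices $j<n$ contribute to $H^i_*(\mathbf Lg^*\mathcal F_q)$. This module therefore has a filtration with $w$ factors, the $l$-th being a subquotient of $H^{i'}_*(\mathrm{Fr}_q^*\mathcal H_l)$ for some $i'>0$. Multiplying by the forms $\theta h_l^q$ one after another, we see that $\theta^wh^qH^i_*(\mathbf Lg^*\mathcal F_q)$ vanishes in degrees $\ge w\delta q+O(1)$. By (i) and the projection formula, so does $\theta^{w+1}h^qH^i_*(\mathcal F_q\otimes^{\mathbf L}\mathcal O_V)$.

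In these degrees we obtain an injection
$$H^i_*(\mathcal F_q\otimes^{\mathbf L}\mathcal O_V)\hookrightarrow H^i_*\big(\mathcal F_q\otimes^{\mathbf L}\mathcal O_V/(\theta^{w+1}h^q)\big).$$
The sheaf $\mathcal O_V/(\theta^{w+1}h^q)$ is filtered by sheaves $\mathcal O_{V'}(-j)$ with $V'\in\mathcal V$, $\dim V'<\dim V$ and $j\le w\delta q+O(1)$. The induction hypothesis now gives (1).

Finally, $\mathbf P^n$ is Frobenius split, so $H^i(\mathcal F(\nu))$ injects into $H^i(\mathcal F_q(q\nu))$. If $\nu>nw\delta$ and $q$ is large, this group is zero by (1) for $V=\mathbf P^n$. $\square$

**2. Truncated Koszul complexes.** In this section we turn Theorem 1.3 into a bound for $\operatorname{reg}(S/I)$, assuming that certain Koszul homology can be computed from finite jets. Here and in Section 3, $I$ is generated by forms $f_1,\ldots,f_t$ of degree exactly $d$. None of our estimates depends on $t$.

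Let $z$ be a finite sequence in a ring, $\mathfrak z$ the ideal it generates, and $M$ a module. We denote the Koszul complex by $K(z;M)$ and its homology by $H_j(z;M)$. For $1\le a\le b$ we set
$$H_j^{a,b}(M):=\operatorname{im}\big(H_j(z;M/\mathfrak z^bM)\to H_j(z;M/\mathfrak z^aM)\big),$$
and we write $\tau_j:H_j(z;M)\to H_j^{a,b}(M)$ for the natural map. The long exact sequences show that all $\tau_j$ are bijective provided that
$$H_\bullet(z;\mathfrak z^aM)\to H_\bullet(z;M)\ \text{ and }\ H_\bullet(z;\mathfrak z^bM)\to H_\bullet(z;\mathfrak z^aM)\ \text{ are zero.}\tag{2}$$

Let $Y$ be a smooth projective variety and $g:Y\to X\subset\mathbf P^n$ a morphism. Let $\hat Y\to Y$ be the pullback of $\mathbf A^{n+1}\setminus\{0\}\to\mathbf P^n$, with coordinate functions $y_0,\ldots,y_n$. We identify graded quasi-coherent sheaves on $\hat Y$ with quasi-coherent sheaves on $Y$. Putting $z_i:=x_i-y_i$, of degree one, we have
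$$B:=\mathcal O_{\hat Y}\otimes_kS/I=\mathcal O_{\hat Y}[z_0,\ldots,z_n]/\big(f_1(y+z),\ldots,f_t(y+z)\big).$$
The Koszul complex of $z$ resolves the graph of $\hat Y\to\mathbf A^{n+1}$, and hence
$$H_j(z;B)\simeq L_jg^*\mathcal O_X,\tag{3}$$
where the derived pullback is taken from $\mathbf P^n$.

Suppose that, after a linear change of coordinates, $z_0,\ldots,z_{n-m}$ is a $B$-regular sequence along $V(\mathfrak z)$, where $1\le m\le n+1$. Then (3) remains true if we set these variables equal to zero and let $z$ denote the remaining ones. We call the resulting algebra, still denoted by $B$, a *model with $m$ variables*. For $m=n+1$ there is no condition. Put
$$N=N(m,b):=2^m\binom{b+m-1}{m}.$$

Since $f_i(y)=0$, we can write $f_i(y+z)=\sum_lz_lf_{il}$. Let $\mathcal I$ be the ideal sheaf of $X$. Up to sign, the natural surjection $\mathcal O_Y(-d)^t\to g^*\mathcal I\simeq H_1(z;B)$ sends the $i$-th basis element to the class of the cycle $(f_{il})_l$.

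**Lemma 2.1.** *For a model with $m$ variables, the sheaves $H^{a,b}_j(B)$ and the kernel $\mathcal N'$ of $\mathcal O_Y(-d)^t\to H_1(z;B/\mathfrak z^aB)$ are $3Nd$-split.*

*Proof.* The module $T_b:=\mathcal O_{\hat Y}[z]/\mathfrak z^b$ is free on the $\binom{b+m-1}{m}$ monomials of degree less than $b$. The quotient $B/\mathfrak z^bB$ is the cokernel of a map $\phi:T_b(-d)^t\to T_b$. The entries of $\phi$ are Taylor coefficients of the $f_i$, so they are forms in $y$ of degree at most $d$. Let $(K_\bullet,\partial)$ be the Koszul complex of $z$ over $\mathcal O_{\hat Y}[z]$, and consider
$$\beta_j=(\partial,\phi):(K_j\otimes T_b)\oplus(K_{j-1}\otimes T_b(-d)^t)\to K_{j-1}\otimes T_b,$$
$$\gamma_j=(\partial,\phi):(K_{j+1}\otimes T_a)\oplus(K_j\otimes T_a(-d)^t)\to K_j\otimes T_a .$$
Let $\alpha_j$ be the projection from the source of $\beta_j$ to $K_j\otimes T_b$, followed by the truncation to $K_j\otimes T_a$. Then $H_j^{a,b}(B)$ is the image of $\ker\beta_j\to\operatorname{coker}\gamma_j$. The associated block matrix $\Phi_j$ has at most $N$ rows, so its minors have degree at most $Nd$. Also $K_j\otimes T_a$ is generated in degrees at most $m+a-1\le Nd$. Thus Lemma 1.2 applies with $c=Nd$.

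Next, let $\alpha':\mathcal O_Y(-d)^t\to K_1\otimes T_a$ be given by the $f_{il}$. Then $\mathcal N'$ is the projection of $\ker(\alpha',\gamma_1)$ to $\mathcal O_Y(-d)^t$. We apply Lemma 1.2 with $\beta=(\alpha',\gamma_1)$, with $\alpha$ this projection, and with $\gamma=0$. At most $N$ rows of the block matrix have nonconstant entries, so again we may take $c=Nd$. $\square$

**Proposition 2.2.** *Let $\delta\ge2d$. Assume that for every morphism $g:Y\to X$ from a smooth projective variety there are a model $B$ with $m$ variables, integers $a\le b$, and a form $h_0$ nonzero on $Y$, such that $h_0$ annihilates the kernel and cokernel of every $\tau_j$ and*
$$3N(m,b)\,d+2\deg h_0\le\delta.$$
*Then $\operatorname{reg}(S/I)\le(n+1)^2\delta$.*

*Proof.* We apply Theorem 1.3 to the sheaf $\mathcal Z$ defined by
$$0\to\mathcal Z\to\mathcal O(-d)^t\to\mathcal I\to0 .$$
By [dJ], every subvariety $V\subset\mathbf P^n$ is the image of a generically finite morphism $g$ from a smooth projective variety $Y$.

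If $V\not\subset X$, then some $f_i$ is nonzero on $Y$. By the Koszul relations, $f_i:\mathcal Z(-d)\to\mathcal Z$ factors through $\mathcal O(-2d)^t$. Hence all $L_jg^*\mathcal Z$ are $2d$-split.

If $V\subset X$, then all $L_jg^*\mathcal O_X$ are $\delta$-split by (3) and Lemmas 2.1 and 1.1. We have $L_jg^*\mathcal Z\simeq L_{j+2}g^*\mathcal O_X$ for $j\ge1$, and there is an exact sequence
$$0\to L_2g^*\mathcal O_X\to g^*\mathcal Z\to\mathcal N\to0,$$
where $\mathcal N$ is the kernel of $\mathcal O_Y(-d)^t\to H_1(z;B)$. As $\mathcal N'/\mathcal N$ embeds into $\ker\tau_1$, the same lemmas show that $\mathcal N$ is $\delta$-split.

Theorem 1.3 thus applies with $w=n+1$, and $H^i(\mathcal Z(\nu))=0$ for $i>0$ and $\nu>n(n+1)\delta$. For such $\nu$ it follows that $I_\nu=H^0(\mathcal I(\nu))$ and that $H^i(\mathcal I(\nu))=0$ for $i>0$. So all local cohomology modules of $I$ vanish in these degrees, and $\operatorname{reg}(S/I)\le n(n+1)\delta+n\le(n+1)^2\delta$. $\square$

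**3. Controlling Koszul homology along the singularities.** We now verify the hypothesis of Proposition 2.2 in three situations. For Du Bois and F-pure schemes the maps $\tau_j$ are bijective. For Cohen-Macaulay schemes, and for schemes with tangent cones of bounded regularity, we construct a suitable form $h_0$.

We use Schwede's description of Du Bois singularities ([S1, 4.6]). Let $Z$ be a reduced, nowhere dense closed subscheme of a smooth variety in characteristic zero. Let $\pi$ be a log resolution of this pair that is an isomorphism outside $Z$, and let $E$ be the reduced preimage of $Z$. Then $Z$ is Du Bois if and only if $\mathcal O_Z\to\mathbf R\pi_*\mathcal O_E$ is a quasi-isomorphism. In positive characteristic, a finitely generated $k$-algebra is F-pure if and only if its Frobenius map splits. Both properties are preserved by products with smooth varieties.

The next theorem is a form of the Briançon-Skoda theorem for Koszul homology. The exact subcomplexes in its proof go back to Lipman and Teissier ([LT]), and were applied to syzygies by Lazarsfeld and Lee ([LL]). The use of the resolution of a power of an ideal, in the Du Bois case, is taken from Ma, McDonald, R.G. and Schwede ([MMRS]). For the F-pure case compare [HW].

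**Theorem 3.1.** *Let $R$ be a finitely generated $k$-algebra that is Du Bois or F-pure, and let $z=z_1,\ldots,z_m$ be elements of $R$, $m\ge1$. Then the maps*
$$H_i(z;\mathfrak z^m)\to H_i(z;R)\quad\text{and}\quad H_i(z;\mathfrak z^{j+2m})\to H_i(z;\mathfrak z^j)$$
*are zero for all $i\ge0$ and $j\ge1$. In particular, (2) holds for $M=R$, $a=m$ and $b=3m$.*

*Proof.* We allow $j=0$, and we set $b:=m$ if $j=0$ and $b:=j+2m$ otherwise. The case $i=0$ is clear because $b>j$. So let $\xi$ be a Koszul cycle of homological degree $i\ge1$ with coefficients in $\mathfrak z^b$.

Assume first that $R$ is F-pure. Raising the coefficients of $\xi$ to the $q$-th power gives a cycle $\xi^{[q]}$ of $K(z_1^q,\ldots,z_m^q;R)$. It lies in the subcomplex whose $l$-th term has coefficients in $\mathfrak z^{(b+i-l)q}$. All these exponents are at least $q$. On the blowup of $\mathfrak z$ the sections $z_1^q,\ldots,z_m^q$ generate $\mathcal O(q)$, so their Koszul complex is exact there. By Serre's theorems our subcomplex is exact for large $q$.

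Hence $\xi^{[q]}=\partial\eta$, where $\eta$ has coefficients in
$$\mathfrak z^{(b-1)q}\subset\mathfrak z^{(j+m-1)q}\subset(\mathfrak z^j)^{[q]}.$$
Applying a splitting of $\mathrm{Fr}_q$ to the coefficients, we exhibit $\xi$ as the boundary of a chain with coefficients in $\mathfrak z^j$.

Now assume that $R$ is Du Bois. Embed $\operatorname{Spec}R$ in an affine space and choose $\pi$ and $E$ as above, such that the preimage of $V(\mathfrak z)$ is a Cartier divisor $D$. Then $R\simeq\mathbf R\Gamma(\mathcal O_E)$. Let $E'$ be the union of the components of $E$ not contained in $D$. Since $E$ is reduced, $\mathfrak z^l\mathcal O_E\simeq\mathcal O_{E'}(-lD)$ for $l\ge1$. These sheaves are the pullbacks of $\mathcal O(l)$ under the morphism $E'\to\mathbf P^{m-1}$ defined by $z$.

Put $c:=1$ if $j=0$ and $c:=j+m$ otherwise. The image of $\xi$ is a global cycle in the subcomplex of $K(z;\mathfrak z^c\mathcal O_E)$ whose $l$-th term has coefficients in $\mathfrak z^{b+i-l}\mathcal O_E$. (Note that $b+i-m\ge c$.) This subcomplex is the pullback of a twisted Koszul complex on $\mathbf P^{m-1}$, so it is exact. Therefore $\xi$ maps to zero in the homology of $K(z;R)\otimes\mathbf R\Gamma(\mathfrak z^c\mathcal O_E)$.

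It remains to factor the inclusion $\mathfrak z^b\subset\mathfrak z^j$ through $\mathfrak z^b\to\mathbf R\Gamma(\mathfrak z^c\mathcal O_E)$ in the derived category of $R$. For $j=0$ we use the map to $\mathbf R\Gamma(\mathcal O_E)\simeq R$.

For $j\ge1$, let $G$ be the minimal free resolution of $(Z_1,\ldots,Z_m)^j$ over $k[Z_1,\ldots,Z_m]$, and let $Z_l$ act on $R$ as $z_l$. This resolution is linear of length $m-1$. Let $\mathcal G\subset G\otimes\mathcal O_E$ be the subcomplex whose $l$-th term has coefficients in $\mathfrak z^{m-l}\mathcal O_E$. The augmented complex $\mathcal G\to\mathfrak z^c\mathcal O_E\to0$ is the pullback of an exact complex of vector bundles on $\mathbf P^{m-1}$, so it is exact. We obtain a morphism
$$\mathbf R\Gamma(\mathfrak z^c\mathcal O_E)\simeq\mathbf R\Gamma(\mathcal G)\longrightarrow\mathbf R\Gamma(G\otimes\mathcal O_E)\simeq G\otimes R\longrightarrow\mathfrak z^j .$$
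The resulting homomorphism $\mathfrak z^b\to\mathfrak z^j$ becomes the inclusion when composed with $\mathfrak z^j\subset R$. Hence it is the inclusion. $\square$

**Proposition 3.3.** *Let $g:Y\to X$ be as in Section 2, and let $X_0$ be the connected component of $X$ containing $g(Y)$. Assume that $X_0$ is locally Cohen-Macaulay of codimension $r$. Let $a\ge1$ be such that, for every closed point $x\in X_0$, the ideal $\mathfrak m_x^a$ lies in every minimal reduction of $\mathfrak m_x\subset\mathcal O_{X,x}$. Then there are a model with $r$ variables and a form $h_0$, nonzero on $Y$ and of degree at most $\binom{a+r}{r}^2d$, that annihilates the kernels and cokernels of the maps $\tau_j$ for $b=a$.*

*Proof.* Set $s:=n-r$ and $u:=\binom{a+r}{r}$. In general coordinates, $x_0,\ldots,x_s$ have no common zero on $X_0$. They define a quasi-finite map from the punctured cone over $X_0$ to $\mathbf A^{s+1}$, which is flat by the Cohen-Macaulay property. So $z_0,\ldots,z_s$ is a regular sequence along $V(\mathfrak z)$, and we obtain a model $B$ with $r$ variables.

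Let $y\in\hat Y$ be a closed point lying over $x\in X_0$. The fiber of $B$ at $y$, localized at $\mathfrak z$, is the quotient of $\mathcal O_{X,x}$ by those linear forms in $x_0,\ldots,x_s$ that vanish at $x$. For fixed $y$ and general coordinates these forms generate a minimal reduction of $\mathfrak m_x$. The fibers of $B/\mathfrak z^aB$ and $B/\mathfrak z^{a+1}B$ at $y$ then have the same dimension.

This equality is a constructible condition on the pair formed by $y$ and the coordinate system, so it holds on a dense open set of pairs. We may therefore choose the coordinates so that $\mathfrak z^aB/\mathfrak z^{a+1}B$ is a torsion sheaf on $\hat Y$.

The presentation matrix $\phi$ of $B/\mathfrak z^{a+1}B$ has $u$ rows. Hence $h:=h_\phi$ has degree at most $ud$, and $h\mathfrak z^aB\subset\mathfrak z\cdot\mathfrak z^aB$. Since $\mathfrak z^aB$ has at most $u$ generators, the determinant trick shows that it is locally annihilated by an element $h^u+\zeta$ with $\zeta\in\mathfrak z$. As $\mathfrak z$ annihilates Koszul homology, $h_0:=h^u$ annihilates $H_\bullet(z;\mathfrak z^aB)$. The long exact sequence gives the assertion. $\square$

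For arbitrary schemes we use a compactness argument on a parameter space of local free resolutions.

**Theorem 3.4.** *For all $n$ and $\rho$ there are integers $a\le b$ and $C$ with the following property. Assume that the tangent cones of $X$ at its closed points have regularity at most $\rho$. Let $g:Y\to X$ be as in Section 2, and let $B$ be the model with $m=n+1$ variables. Then some form $h_0$ of degree at most $Cd$, nonzero on $Y$, annihilates the kernels and cokernels of all $\tau_j$.*

*Proof.* *Step 1: the resolutions form a bounded family.* Let $\kappa$ be a field, and consider a complex
$$P:\quad0\to P_m\xrightarrow{\varphi_m}\cdots\xrightarrow{\varphi_1}P_0=\kappa[[z]]$$
of finite free $\kappa[[z]]$-modules. Put $r_j:=\sum_{l\ge j}(-1)^{l-j}\operatorname{rank}P_l$. We call $P$ *$\ell$-exact* if $r_j\ge0$ and
$$\dim_\kappa\kappa[[z]]/\big(I_{r_j}(\varphi_j)+\mathfrak z^\ell\big)<\binom{\ell+m-j}{m-j+1}\quad\text{for }1\le j\le m.\tag{4}$$
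In a local ring of dimension at least $m-j+1$, the colength of the $\ell$-th power of the maximal ideal is at least the right hand side. So (4) forces $I_{r_j}(\varphi_j)$ to be the unit ideal or to have height at least $j$. By the Buchsbaum-Eisenbud criterion ([BE]), an $\ell$-exact complex is acyclic.

Let $y\ne0$ be a closed point of the cone over $X$. The tangent cone of $k[[z]]/(f(y+z))$ is a polynomial ring in one variable over a tangent cone of $X$, so it has regularity at most $\rho$. The ranks in its minimal graded resolution over $k[z]$, and the degrees of the entries, are therefore bounded in terms of $m$ and $\rho$. This resolution is the associated graded complex of a filtered free resolution $P$ of $k[[z]]/(f(y+z))$ (see [RS]).

The ideal of initial forms of $I_{r_j}(\varphi_j)$ contains the corresponding ideal of minors of the graded resolution. By [BE] it thus contains a regular sequence of $j$ forms of some degree $D$, depending only on $m$ and $\rho$. The left hand side of (4) is then at most $D^j\binom{\ell+m-j-1}{m-j}$. So $P$ is $\ell$-exact for some $\ell$ depending only on $m$ and $\rho$, and its ranks belong to a finite list.

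For each rank sequence in the list, take the polynomial ring over $\mathbf Z$ in all the coefficients of all the matrix entries, modulo the relations $\varphi_j\varphi_{j+1}=0$. The inequalities (4) are rank conditions on finitely many finite matrices, so they define a quasi-compact open subset of its spectrum. Cover these open sets by finitely many affine ones. We obtain finitely many rings $\Lambda$, not necessarily Noetherian, each with a complex $P$ over $\Lambda[[z]]$. For a $\Lambda$-algebra $A$ let $P_A$ be the induced complex over $A[[z]]$. By construction:

(i) $P_\kappa$ is acyclic whenever $\kappa$ is a field;

(ii) if $A$ is local, every complex over $A[[z]]$ with ranks in our list and with $\ell$-exact closed fiber is of the form $P_A$, for one of the rings $\Lambda$.

*Step 2: the choice of $a$ and $b$.* Set $M_A:=H_0(P_A)$ and $\bar P:=P/\mathfrak zP$. The complex $\bar P$ is bounded and finite free over $\Lambda$, so the surjective quasi-isomorphism $K(z;P)\to\bar P$ has a $\Lambda$-linear section. This section induces chain maps
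$$\psi:\bar P\otimes_\Lambda A\to K(z;M_A),$$
natural in $A$, which are quasi-isomorphisms when $P_A$ is acyclic. Let $\tau_{j,A}:H_j(\bar P\otimes A)\to H_j^{a,b}(M_A)$ be the induced maps. The modules $M_A/\mathfrak z^bM_A$ are finitely presented over $A$, and their formation commutes with base change.

Let $\kappa$ be a residue field of $\Lambda$. By the Artin-Rees lemma there is a $c$ such that every Koszul cycle with coefficients in $\mathfrak z^{l+c+1}M_\kappa$ lies in $\mathfrak z^{l+1}$ times the module of cycles. Since $\mathfrak z$ annihilates Koszul homology, such a cycle bounds a chain with coefficients in $\mathfrak z^lM_\kappa$. Hence $H_\bullet(\bar P\otimes\kappa)\to H_\bullet(z;M_\kappa/\mathfrak z^aM_\kappa)$ is injective for $a\gg0$. Moreover, for any fixed $a$ its image is $H_\bullet^{a,b}(M_\kappa)$ for $b\gg0$.

Both conditions define constructible subsets of $\operatorname{Spec}\Lambda$. The first sets increase with $a$, and the second increase with $b$. Since $\operatorname{Spec}\Lambda$ is compact in the constructible topology, we can choose first $a$ and then $b$ so that all $\tau_{j,\kappa}$ are bijective, for all residue fields of all our rings $\Lambda$.

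*Step 3: a uniform annihilator.* Form the matrices $\gamma_j,\Phi_j,\beta_j$ of Lemma 2.1 from the presentation $\varphi_1$ of $M_A$, and call their cokernels $Q_j',Q_j,Q_j''$. These modules depend only on $M_A/\mathfrak z^bM_A$ and commute with base change. They fit into exact sequences
$$0\to H_j^{a,b}(M_A)\to Q_j'\xrightarrow{\varepsilon}Q_j\to Q_j''\to0.\tag{5}$$
Let $Q_A$ be the direct sum of all of them for $0\le j\le m$. We claim that there is an integer $c$ such that, for all $e\ge0$ and all $\Lambda$-algebras $A$,
$$\operatorname{Fitt}_{e-1}(Q_A)=0\ \Longrightarrow\ \operatorname{Fitt}_e(Q_A)^c\text{ annihilates }\ker\tau_{j,A}\text{ and }\operatorname{coker}\tau_{j,A}.\tag{6}$$

Only finitely many $e$ matter, and the Fitting ideals are finitely generated. It therefore suffices to treat one $e$ and one element $\eta\in\operatorname{Fitt}_e(Q_\Lambda)$. Put $\Lambda_e:=\Lambda/\operatorname{Fitt}_{e-1}(Q_\Lambda)$.

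Over $\Lambda_e[1/\eta]$ the module $Q$ is projective, so (5) splits. In particular $H_j^{a,b}$ is finite projective and commutes with base change. Choose retractions $\pi:Q_j'\to H_j^{a,b}$, and write again $\psi$ for the maps $\bar P_j\to Q_j'$. The maps $\pi\psi$ define a chain map from $\bar P$ to the complex with terms $H_j^{a,b}$ and zero differential. By Step 2 it is a quasi-isomorphism over every residue field, hence a homotopy equivalence.

Let $\iota$ be a homotopy inverse and put $u:=\iota\pi:Q_j'\to\bar P_j$. Since $\iota$ takes values in cycles and $\pi\psi\iota=1$, the map $\psi u$ is the identity on $H_j^{a,b}=\ker\varepsilon$. So there are maps $\sigma:\bar P_j\to\bar P_{j+1}$ and $v:Q_j\to Q_j'$ with
$$\partial u=0,\qquad u\psi=1-\partial\sigma-\sigma\partial,\qquad\psi u=1+v\varepsilon .$$
All the modules involved are finitely presented. Clearing denominators, we get maps over $\Lambda_e$ satisfying the same identities with $1$ replaced by a power of $\eta$. These identities persist under any base change $\Lambda_e\to A$. They show that this power of $\eta$ annihilates the kernel and cokernel of $\tau_{j,A}$, and (6) follows.

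*Step 4: conclusion.* Let $A$ be the local ring of $\hat Y$ at a closed point. The algebra $A[[z]]/(f(y+z))$ is a completion of $A\otimes_kS/I$, so it is flat over $A$. The $\ell$-exact resolution of its closed fiber from Step 1 therefore lifts to a free resolution over $A[[z]]$. By (ii) this resolution is of the form $P_A$. Completion does not change Koszul homology, so $\tau_{j,A}$ is identified with the stalk of $\tau_j$.

Let $Q$ be the direct sum of the cokernels of the matrices $\gamma_j,\Phi_j,\beta_j$ formed on $\hat Y$ from $f_1,\ldots,f_t$, and let $e$ be its generic rank. The stalk of $Q$ is $Q_A$, and $\operatorname{Fitt}_{e-1}(Q)=0$. The form $h:=\prod_jh_{\gamma_j}h_{\Phi_j}h_{\beta_j}$ is nonzero on $Y$, lies in $\operatorname{Fitt}_e(Q)$, and has degree at most $3(m+1)Nd$. By (6) we may take $h_0:=h^c$. $\square$

**4. Castelnuovo-Mumford regularity.** We now combine the preceding results to prove the main theorem. We then give the examples showing that its coefficients must grow exponentially.

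**Theorem 4.1.** *Let $k$ be an algebraically closed field and $S=k[x_0,\ldots,x_n]$. Let $I\subset S$ be a nonzero proper ideal generated by forms of degree at most $d$, and set $X=\operatorname{Proj}(S/I)$.*

(a) *If $X$ is Du Bois (in characteristic zero) or F-pure (in positive characteristic), then*
$$\operatorname{reg}(S/I)\le3(n+1)^2\,19^{n+1}d.$$

(b) *If $X$ has rational singularities (in characteristic zero) or is F-rational (in positive characteristic), then*
$$\operatorname{reg}(S/I)\le5(n+1)^2\,4^nd.$$

(c) *If $X$ is locally Cohen-Macaulay, with components of codimension at most $r$ and with multiplicity at most $\mu$ at every closed point, then*
$$\operatorname{reg}(S/I)\le5(n+1)^2(\mu+1)^{2r}d.$$
*One can always take $\mu=d^r$.*

(d) *If the tangent cones of $X$ at its closed points have regularity at most $\rho$, then $\operatorname{reg}(S/I)\le C(n,\rho)\,d$, where $C(n,\rho)$ depends only on $n$ and $\rho$.*

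*Proof.* Replacing $I$ by $I_{\ge d}$ does not change $X$ and does not decrease $\operatorname{reg}(S/I)$. So we may assume that all generators have degree $d$, and apply Proposition 2.2.

(a) Take the model with $m=n+1$ variables. Near $V(\mathfrak z)$, the spectrum of $B$ is locally the product of an open subset of $X$ with a smooth variety, so it is Du Bois or F-pure there. Since Koszul homology is supported on $V(\mathfrak z)$, Theorem 3.1 shows that the $\tau_j$ are bijective for $a=m$ and $b=3m$. We take $h_0=1$, and note that
$$N(m,3m)\le2^m\binom{4m}{m}\le2^m(256/27)^m<19^m .$$

(b) The scheme $X$ is normal and locally Cohen-Macaulay. Consider a component of codimension $r$ and dimension $s=n-r$. If $s\ge1$, the Briançon-Skoda theorem for rational and F-rational singularities ([LT], [HH]) says that $\mathfrak m_x^s$ lies in every minimal reduction of $\mathfrak m_x$. So Proposition 3.3 applies with $a=\max\{1,s\}$. Writing $u=\binom{a+r}{r}$, we obtain
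$$3N(r,a)\,d+2\deg h_0\le(3\cdot2^ru+2u^2)\,d.\tag{7}$$
Since $a+r\le n+1$, both $u$ and $2^r$ are at most $2^n$. We may thus take $\delta=5\cdot4^nd$.

(c) A minimal reduction of $\mathfrak m_x$ has colength at most $\mu$, so it contains $\mathfrak m_x^\mu$. We apply Proposition 3.3 with $a=\mu$. In (7), both $u$ and $2^r$ are then at most $(\mu+1)^r$.

For the last assertion, suppose that $X$ has codimension $r'\le r$ at $x$. Then $r'$ general elements of $I_d$, together with $n-r'$ general linear forms through $x$, define a scheme having $x$ as an isolated point. By Bézout's theorem its length at $x$ is at most $d^{r'}$, and this length bounds the multiplicity of $X$ at $x$.

(d) With the integers $b$ and $C$ of Theorem 3.4, take $\delta=(3N(n+1,b)+2C)\,d$. $\square$

For the saturated ideal we can allow finitely many arbitrary singular points, by the hyperplane section argument used in [Fa].

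**Corollary 4.2.** *If $k$ has characteristic zero, $n\ge2$, and $X$ is Du Bois outside a finite set, then $\operatorname{reg}(X)\le3n^2\,19^nd$.*

*Proof.* Let $l$ be a general linear form. The scheme $X\cap V(l)$ avoids the finite set and is Du Bois ([Ko, Ch. 6]). Multiplication by $l$ on $S/I$ has a kernel of finite length, so for $i\ge1$ there are exact sequences
$$H^{i-1}_{S_+}(S/(I,l))_\nu\to H^i_{S_+}(S/I)_{\nu-1}\to H^i_{S_+}(S/I)_\nu .$$
They give $\operatorname{reg}(X)\le\operatorname{reg}(S/(I,l))$, and Theorem 4.1(a) applies in $\mathbf P^{n-1}$. $\square$

The first example is built from products of ideals of pure powers. Such products, related to the Sierpiński triangle, appear in work of Dao and Eisenbud on linearly presented ideals ([DE]).

*Example 4.3.* Let $e\ge1$ and $d\ge\max\{e,3\}$. We construct a scheme $X\subset\mathbf P^{9e+2}$, Du Bois or F-pure according to the characteristic, which is defined by forms of degree $d$ and satisfies $\operatorname{reg}(X)>2^{e-1}d$.

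Let $u_0,u_1,u_2$ be coordinates on $\mathbf P^2$. For $0\le i<e$ let $V_i$ be a vector space with basis $x_{i0},x_{i1},x_{i2}$. These $3e$ variables and one more variable $w$ are the coordinates of $\mathbf P^{3e}$. Map $V_i\otimes\mathcal O_{\mathbf P^2}$ onto $\mathcal O(2^id)$ by $x_{ic}\mapsto u_c^{2^id}$, and call the kernel $\mathcal K_i$. Set
$$\mathcal K:=\ker\big(V_0\otimes\cdots\otimes V_{e-1}\otimes\mathcal O_{\mathbf P^2}\to\mathcal O((2^e-1)d)\big),\qquad\mathcal R:=\mathcal O_{\mathbf P^2}[w,x]/(\mathcal K).$$
Let $X:=\operatorname{Proj}\mathcal R\subset\mathbf P^2\times\mathbf P^{3e}$, embedded in $\mathbf P^{9e+2}$ by the Segre map.

Locally on $\mathbf P^2$, extend a basis of each $\mathcal K_i$ to a basis of $V_i\otimes\mathcal O$. In these coordinates $\mathcal K$ is spanned by squarefree monomials. So $X$ is locally the product of a smooth surface and a Stanley-Reisner scheme. It is therefore F-pure in positive characteristic, and Du Bois in characteristic zero ([S2]).

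The sheaf $\mathcal K$ has a filtration with factors $\mathcal O((2^i-1)d)\otimes\mathcal K_i\otimes V_{i+1}\otimes\cdots\otimes V_{e-1}$. Consider the sections
$$\big(u_c^d\,x_{0c}\cdots x_{i-1,c}\,x_{ic'}-u_{c'}^d\,x_{0c'}\cdots x_{i-1,c'}\,x_{ic}\big)\,v,\qquad v\in V_{i+1}\otimes\cdots\otimes V_{e-1},$$
of $\mathcal K(d)$. In the $i$-th factor they map to the Koszul relations $(u_c^{2^id}x_{ic'}-u_{c'}^{2^id}x_{ic})\,v$, which generate that factor. Hence $\mathcal K(d)$ is globally generated. So $X$ is defined by equations of bidegree $(d,e)$ in the product, and by forms of degree $d$ in $\mathbf P^{9e+2}$.

Let $\nu:=(2^{e-1}+1)d-3\ge e$. Since $w$ is a nonzerodivisor, $H^0(\mathbf P^2,\mathcal R_\nu(\nu))$ embeds into $H^0(X,\mathcal O_X(\nu))$. The direct summand of $\mathcal R_\nu$ that is linear in each $V_i$ is $w^{\nu-e}\,\mathcal O((2^e-1)d)$. It contributes all forms in $u$ of degree $3(2^{e-1}d-1)$.

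Those among them that come from the ambient space lie in the ideal generated by the three powers $u_c^{2^{e-1}d}$. This ideal does not contain $(u_0u_1u_2)^{2^{e-1}d-1}$. Thus $H^1(\mathcal I_X(\nu))\ne0$, and $\operatorname{reg}(X)\ge\nu+1>2^{e-1}d$.

*Example 4.4.* Let $k$ have characteristic zero, let $n=3e$, and let $a\ge e$. Let $J\subset S$ be generated by the maximal minors $g_1,\ldots,g_D$ of the $e\times2e$ Hankel matrix in $x_2,\ldots,x_n$. These $D=\binom{2e}{e}$ minors are linearly independent by the Eagon-Northcott resolution, and $S/J$ has rational singularities ([CMSV]). Put $g_0=g_{D+1}=0$ and
$$I:=(x_0^ag_j+x_1^ag_{j-1}\mid1\le j\le D+1)+(x_2,\ldots,x_n)J .$$
This ideal is generated in degrees at most $d:=e+a$. Over $T:=k[x_0,x_1]$ the module $J/I$ has finite length and has a resolution
$$0\to T(-e-(D+1)a)\to T(-e-a)^{D+1}\to T(-e)^D\to J/I\to0 .$$
Hence $\operatorname{Proj}(S/I)=\operatorname{Proj}(S/J)$ has rational singularities, while
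$$\operatorname{reg}(S/I)\ge e+(D+1)a-2\ge\tfrac12\binom{2e}{e}d .$$

The ideal in Example 4.4 is not saturated. We do not know whether, for varieties with rational singularities, $\operatorname{reg}(X)$ is bounded by $d$ times a polynomial in $n$.
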